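\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Invariant hypersurfaces of Anosov semi-sprays]{Finiteness of invariant hypersurfaces of Anosov semi-sprays and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C24, 37D20, 53A20, 53C60}

\begin{abstract}
We consider smooth second order equations on a closed manifold of dimension at least three whose flow is Anosov, with weak foliations transverse to the fibers. We prove that there are only finitely many closed invariant hypersurfaces unless the solutions are the lines of a strictly convex projective structure. When the flow preserves a volume, the only exceptions come from arithmetic hyperbolic manifolds. For these flows this answers a question of Marshall Reber and Terek, with no assumption of analyticity. As an application, an Anosov Finsler metric with infinitely many closed totally geodesic hypersurfaces is the sum of a hyperbolic norm and a closed one-form. The main step is a structure theorem which places each hypersurface in foliations of the universal cover by invariant hypersurfaces.
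\end{abstract}

\maketitle

\section{Introduction}

Totally geodesic hypersurfaces are rare, and a space which has many of them is expected to be very special. Their definition refers only to the geodesics, so the same can be expected of any second order differential equation on a manifold. In this paper we study equations with hyperbolic dynamics.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$ with unit tangent bundle $SM$. Suppose that $F(v)\in v^{\perp}$ depends smoothly on $v\in SM$. The unit speed solutions of
\begin{equation}\label{eqn:path}
\nabla_{\dot\gamma}\dot\gamma=F(\dot\gamma)
\end{equation}
are called \emph{paths}, and the flow $\varphi_t$ that they define on $SM$ is a \emph{semi-spray flow}. Examples include magnetic flows and thermostats, as well as the geodesics of any Finsler metric or affine connection, parametrized by $g$-arc length. An immersed hypersurface is \emph{invariant} if the paths tangent to it stay in it. Hypersurfaces are connected, and two closed ones are identified if they have the same image.

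We assume that $\varphi_t$ is Anosov, with generator $X$ and splitting $\Real X\oplus E^s\oplus E^u$, and that
\begin{equation}\label{eqn:transverse}
(\Real X\oplus E^s)\cap V=(\Real X\oplus E^u)\cap V=0,
\end{equation}
where $V$ is the tangent bundle to the fibers of $SM\to M$. These conditions do not depend on the parametrization of the paths and persist under $C^1$ small changes of $F$. Condition (\ref{eqn:transverse}) is automatic on an Anosov energy level of a convex Hamiltonian \cite{PP}, and so for Anosov Riemannian, Finsler and magnetic flows.

In a closed hyperbolic manifold with $n\geq3$, an infinite family of closed totally geodesic hypersurfaces is dense \cite{Ratner,Shah}, and can exist only if the manifold is arithmetic \cite{BFMS,MM}. Filip, Fisher and Lowe \cite{FFL} proved that a real analytic metric with Anosov geodesic flow and infinitely many such hypersurfaces is hyperbolic. Embedded hypersurfaces had been treated earlier by Zeghib \cite{Zeghib}. Marshall Reber and Terek \cite{MT} extended the theorem of \cite{FFL} to real analytic magnetic flows. For more general analytic volume preserving Anosov flows they showed that each unit vector is tangent to an invariant hypersurface. They asked whether the full theorem holds for all \emph{odd} semi-sprays, those with $F(-v)=-F(v)$. The obstacle is that the proofs in \cite{FFL,MT} rest on Brin's theory of the frame flow, and a general semi-spray has no suitable isometric extension. We prove a theorem for semi-sprays which need not be odd, analytic or volume preserving.

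\begin{thm}\label{thm:main}
Let $n\geq3$ and let $\varphi_t$ be a smooth Anosov semi-spray flow satisfying (\ref{eqn:transverse}). Suppose that $M$ contains infinitely many closed invariant hypersurfaces. Then
\begin{enumerate}
\item their tangent planes are dense among all hyperplanes tangent to $M$, and
\item $M=\Omega/\Gamma$, where $\Omega\subset\Real P^n$ is a strictly convex domain, $\Gamma$ acts projectively, and the paths are the lines of $\Omega$ up to parametrization.
\end{enumerate}
If $\varphi_t$ also preserves a smooth volume, then the paths are, up to parametrization, the geodesics of an arithmetic hyperbolic metric.
\end{thm}

The assumption $n\geq3$ is needed because every closed path on a surface is an invariant hypersurface. The products $N\times\mathbb{S}^1$ show that some hyperbolicity is needed too. In general nothing can be concluded about $g$, which serves only to parametrize the paths. For odd semi-sprays, however, we recover $g$.

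\begin{cor}\label{cor:odd}
If $F$ is odd in Theorem \ref{thm:main}, then $F=0$, the metric $g$ has constant negative curvature, and $M$ is arithmetic. No invariant volume needs to be assumed.
\end{cor}

This answers the question of \cite{MT} for flows satisfying (\ref{eqn:transverse}). We point out that \cite{MT} assumes $E^s\cap V=E^u\cap V=0$ together with the absence of conjugate points. Condition (\ref{eqn:transverse}) is the first of these taken modulo the flow direction, and we do not use the second.

We also obtain rigidity for Finsler metrics. These are taken to be smooth and strongly convex away from the zero section, but not necessarily reversible.

\begin{cor}\label{cor:Finsler}
Let $\mathcal F$ be a Finsler metric with Anosov geodesic flow on a closed connected manifold of dimension at least three. If there are infinitely many closed totally geodesic hypersurfaces, then
\[ \mathcal F(v)=|v|_{g_0}+\beta(v), \]
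where $g_0$ is an arithmetic metric of constant negative curvature and $\beta$ is a closed one-form.
\end{cor}

The one-form cannot be omitted, since adding it does not change the geodesics. When $\mathcal F$ is Riemannian, the corollary is the smooth version of the theorem of Filip, Fisher and Lowe, which they ask for in the introduction of \cite{FFL}.

The proof works with the vector space $W(L)$ of infinitesimal deformations of an invariant hypersurface $L$. The following example shows the mechanism.

\begin{example}\label{ex:model}
Let $L=\{(x,0,y):y>0\}$ in the upper half space. Then
\[ W(L)=\mathrm{span}\left\{\frac1y,\ \frac xy,\ \frac{x^2+y^2}{y}\right\}. \]
The function $w=1/y$ moves $L$ through the parallel vertical planes. Any $u\in W(L)$ is a polynomial on the horocycle $\{w=1\}$. If $u$ is very small and not a multiple of $w$, then far along the horocycle it reaches any given size, and there it is almost a multiple of $w$. In this way a sequence of planes converging to $L$ produces, in the limit, a continuous family of parallel planes.
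\end{example}

This is the polynomial divergence that Margulis combined with minimal sets of unipotent flows \cite{Margulis}. See \cite{MMO} for its use, together with tangencies of circles at infinity, in the study of geodesic planes. We follow that scheme in a setting with no group action and no polynomials. It leads to Theorem \ref{thm:pencil}, a structure theorem which takes the place of the frame flow. We do not address complete hypersurfaces which are not closed, nor whether $\Omega$ has to be an ellipsoid when there is no invariant volume.

In Section 2 we state the structure theorem and deduce Theorem \ref{thm:main} and Corollary \ref{cor:odd}. In Section 3 we study $W(L)$ and show that it approximates nearby hypersurfaces along long paths. The structure theorem is proved in Section 4, and Corollary \ref{cor:Finsler} in Section 5. Two appendices contain the more classical material, the first on the sphere at infinity and the second on semi-sprays with an invariant hypersurface tangent to every hyperplane.

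\section{Rigidity of flows with infinitely many invariant hypersurfaces}

From now on $n\geq3$, the flow is Anosov and satisfies (\ref{eqn:transverse}), and $\Gamma=\pi_1(M)$ acts on the universal cover $\Mt$. We write $C$ and $\lambda$ for uniform positive constants, and $C_R$ for constants which also depend on $R$. The two propositions that follow are proved in Appendix A.

\begin{prop}\label{prop:boundary}
The space $\Mt$ is Gromov hyperbolic, the paths are uniform quasi-geodesics, and there is a path from any point of $\partial\Mt$ to any other. For each $x$, the forward and backward endpoint maps $S_x\Mt\to\partial\Mt$ are homeomorphisms. Their inverses define vector fields $v^+_\xi$ and $v^-_\xi$, jointly continuous in $(x,\xi)$, whose graphs are the weak stable and weak unstable manifolds.

If $\psi_t$ is the flow of $v^+_\xi$, there is a function $b$ with $|db|\leq C$ and $b\circ\psi_t=b+t$ such that
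\begin{equation}\label{eqn:contract}
d\left(\psi_tx,\ \psi_{t+b(x)-b(y)}y\right)\leq C_Re^{-\lambda t}\quad\text{for } d(x,y)\leq R,\ t\geq0 .
\end{equation}
\end{prop}

We call the orbits of $\psi_t$ the \emph{$\xi$-lines}. We will use two standard facts about the non-elementary hyperbolic group $\Gamma$, see \cite[\S8]{Gromov}. It moves any compact proper subset of $\partial\Mt$ into any nonempty open set, and a subgroup with infinite limit set acts minimally on that set.

Let $\Gr$ be the bundle of cooriented hyperplanes of $M$, each identified with its unit normal. A hypersurface with unit normal $\nu$ is invariant if and only if
\begin{equation}\label{eqn:II}
\mathrm{II}(v,v)=g(F(v),\nu)\quad\text{for all unit tangent vectors } v .
\end{equation}
A \emph{leaf} is a complete, simply connected, cooriented invariant hypersurface immersed in $\Mt$. Its normals project to a subset of $\Gr$, its \emph{trace}. A union of traces is called \emph{saturated}, and we say that a leaf lies in a set if its trace does.

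By (\ref{eqn:II}), $\mathrm{II}$ is the $L^2$ projection of $g(F(\cdot),\nu)$ to the quadratic forms on $\nu^\perp$, and this projection is a smooth function of $\nu\in\Gr$. So the normal along an intrinsic geodesic of a leaf solves a fixed smooth ordinary differential equation. It follows that a leaf is determined by one of its normals and that leaves have uniformly bounded geometry. It also follows that any sequence of pointed leaves, after translation by $\Gamma$, has a subsequence converging smoothly on compact sets to a pointed leaf. Limits of leaves are always taken in this sense.

Use coordinates $(y,\rho)\mapsto\exp_y(\rho\nu)$ near a leaf $L$. Equation (\ref{eqn:path}) becomes $\ddot\rho=\Phi$, $\nabla^L_{\dot y}\dot y=\Psi$, where $\Phi$ vanishes on $SL=\{\rho=\dot\rho=0\}$. The graph $\rho=h(y)$ is invariant exactly when $\Hess h(\dot y,\dot y)+dh(\Psi)=\Phi$ on its unit tangent vectors. In terms of the jet $jh=(h,dh)$ this reads
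\begin{equation}\label{eqn:graph}
\Hess h(v,v)=Q(v,jh),\qquad v\in SL,
\end{equation}
where $Q(v,0)=0$ and $Q$ has uniformly bounded derivatives for small $jh$. Let $p\dot\rho+q\rho$ be the linear part of $\Phi$ along $SL$. The linearization of (\ref{eqn:graph}) is
\[ Ju(v)=\Hess u(v,v)+du\left(F(v)^{\top}\right)-p(v)\,du(v)-q(v)\,u, \]
and we define
\[ W(L)=\{u\in C^2(L):Ju=0\}. \]
Along a path in $L$ the equation $Ju=0$ becomes
\begin{equation}\label{eqn:Jacobi}
\ddot u=p\dot u+qu,
\end{equation}
which is the linearized flow on $T(SM)/T(SL)$.

\begin{prop}\label{prop:leaf}
Let $L$ be a leaf and let $\partial L\subset\partial\Mt$ be its limit set.
\begin{enumerate}
\item $L$ is properly embedded. For any $x\in L$ and either sign, $v^\pm_\xi(x)$ is tangent to $L$ if and only if $\xi\in\partial L$. In that case (\ref{eqn:contract}) also holds in the intrinsic metric of $L$.
\item There are continuous functions $r^s<r^u$ on the compact space of pairs $(v,\nu)$, with $\nu$ in the trace of a leaf and $v\perp\nu$ a unit vector, with the following property. The solutions of (\ref{eqn:Jacobi}) are the sums of \emph{stable} solutions, $\dot u=r^su$, and \emph{unstable} solutions, $\dot u=r^uu$. For $t\geq0$ these satisfy $|u(t)|\leq Ce^{-\lambda t}|u(0)|$ and $|u(-t)|\leq Ce^{-\lambda t}|u(0)|$, respectively.
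\end{enumerate}
\end{prop}

Now suppose that there are infinitely many closed invariant hypersurfaces. Their lifts, with either coorientation, will be called \emph{periodic} leaves. They have infinitely many distinct compact traces. Let $Y\subset\Gr$ be the closure of the union of these traces. It is saturated.

\begin{definition}
A \emph{pencil with center $\xi$} on an open set $U\subset\Mt$ is a continuous unit vector field $\nu\perp v^+_\xi$ on $U$ which projects into $Y$ and which, near each $x\in U$, is normal to the leaf determined by $\nu(x)$. If $U$ is not mentioned, then $U=\Mt$.
\end{definition}

Thus a pencil is a foliation by leaves with a common point at infinity, like the parallel planes in Example \ref{ex:model}. As with geodesic laminations of codimension one, compare \cite{Zeghib}, some regularity is automatic.

\begin{lem}\label{lem:Lip}
Pencils are uniformly Lipschitz at distance at least $1$ from the boundary of their domain. Consequently a sequence of pencils on concentric balls with radii tending to infinity subconverges to a pencil, whose center is the limit of the centers.
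\end{lem}

\begin{proof}
The leaves through two nearby points do not cross, so their normals are close. One is then the graph of a function $h$ over a ball of fixed radius about a point $x$ of the other, and $h$ vanishes either identically or nowhere. By (\ref{eqn:graph}) and Gronwall's inequality, $|\Hess h|\leq C|jh(x)|$ on this ball. Taylor's formula then gives $|dh(x)|\leq C|h(x)|$. The second claim follows from the Arzel\`a--Ascoli theorem.
\end{proof}

We can now state the structure theorem.

\begin{thm}\label{thm:pencil}
For every leaf $L$ in $Y$ and every $\xi\in\partial L$ there is a pencil with center $\xi$ which has $L$ as a leaf.
\end{thm}

The main theorem is deduced from it by an exterior ball argument in the manner of Bony \cite{Bony}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $Y\neq\Gr$. As $\Gr$ is connected, some small open ball in the complement of $Y$ has a point $\nu_0\in Y$ on its boundary. So there is a smooth function $f$ near $\nu_0$ with $f\leq0$ on $Y$, $f(\nu_0)=0$ and $df(\nu_0)\neq0$. Let $L$ be a leaf whose normal at $x$ projects to $\nu_0$. The hyperplanes near $\nu_0$ are parametrized by the jets $(y,\rho,\alpha)$ of functions on $L$. The zero section lies in $Y$, so $df(\nu_0)$ vanishes on its tangent space. Hence
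\[ f(x,\rho,\alpha)=c_1\rho+c_2\,\alpha(v)+O(\rho^2+|\alpha|^2) \]
for some unit vector $v\in T_xL$ and $(c_1,c_2)\neq(0,0)$.

Write $v=v^+_\xi(x)$ and take a pencil with center $\xi$ containing $L$. Its leaf through $\exp_x(\rho\nu)$ has a jet $(x,\rho,\alpha_\rho)$, with $|\alpha_\rho|\leq C|\rho|$ by Lemma \ref{lem:Lip}. This leaf is tangent to $v^+_\xi$. The curve $\rho\mapsto v^+_\xi(\exp_x(\rho\nu))$ lies in a weak stable manifold, so the normal component of this vector is $r^s(v)\rho+o(\rho)$. Therefore $\alpha_\rho(v)=r^s(v)\rho+o(\rho)$. Since $f(x,\rho,\alpha_\rho)\leq0$ for both signs of $\rho$, we get
\[ c_1+c_2r^s(v)=0. \]
A pencil centered at the backward endpoint of $v$ gives $c_1+c_2r^u(v)=0$ in the same way. As $r^s<r^u$, we obtain $c_1=c_2=0$, a contradiction. This proves (1).

Every hyperplane is now tangent to a leaf. By Proposition \ref{prop:flat}, $M=\Omega/\Gamma$ with $\Omega$ properly convex, and the paths are the lines. Benoist \cite{Benoist} proved that such an $\Omega$ is strictly convex when $\Gamma$ is hyperbolic, which gives (2). He also proved that the geodesic flow of the Hilbert metric then has a finite invariant measure in the Lebesgue class only if $\Omega$ is an ellipsoid. That flow is a time change of $\varphi_t$ by a positive continuous factor, so it has such a measure when $\varphi_t$ preserves a volume. In that case $\Omega/\Gamma$ is a closed hyperbolic manifold with infinitely many closed totally geodesic hypersurfaces, and it is arithmetic by \cite[Theorem 1.1]{BFMS}.
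\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:odd}]
Since $Y=\Gr$, equation (\ref{eqn:II}) gives $g(F(v),\nu)=g(F(-v),\nu)$ for all $\nu\perp v$. So $F$ is even as well as odd, and $F=0$. By Beltrami's theorem the projectively flat metric $g$ has constant curvature, which is negative because the flow is Anosov. Arithmeticity follows from \cite{BFMS}.
\end{proof}

\section{The space $W$ and nearby leaves}

In this section balls in a leaf are intrinsic. By polarization $|\Hess e|\leq C(|je|+\sup_v|Je(v)|)$ at each point, so Gronwall's inequality gives
\begin{equation}\label{eqn:Gronwall}
\sup_{B(x,R)}|je|\leq C_R\Big(|je(x)|+\sup_{B(x,R)}|Je|\Big).
\end{equation}
In particular the evaluation map $u\mapsto ju(x)$ is injective on $W(L)$. When $F=0$, our equation says that $\Hess u$ is $u$ times a fixed tensor. Solution spaces of that kind are studied through the evaluation map in \cite{HPW}, and we use the map in the same way.

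We record some consequences of (\ref{eqn:Gronwall}). Suppose that $e_k$ is defined on $B(x_k,R_k)\subset L_k$, with $R_k\to\infty$, $je_k(x_k)$ bounded and $\sup|Je_k|\to0$. Then $e_k$ subconverges in $C^2$ on compact sets to an element of $W(L)$, where $L$ is a limit leaf. It follows that $\dim W$ is upper semicontinuous and that
\begin{equation}\label{eqn:sup}
|ju(x)|\leq C\sup_{B(x,1)}|u|\quad\text{for } u\in W(L).
\end{equation}
A nonzero $u\geq0$ in $W(L)$ is positive, since its jet would vanish at a zero. Its stable and unstable parts along any path are then nonnegative, so $r^s\leq\dot u/u\leq r^u$. Thus positive elements of $W(L)$ satisfy
\begin{equation}\label{eqn:Harnack}
|d\log u|\leq C .
\end{equation}

Given $\xi\in\partial L$, we define the \emph{stable part} of a function $u$ by
\[ \sigma u=\frac{r^uu-du(v^+_\xi)}{r^u-r^s}, \]
where $r^s$ and $r^u$ are evaluated at $v^+_\xi$. If $u\in W(L)$, then $\sigma u$ is stable and $u-\sigma u$ is unstable along each $\xi$-line. In Example \ref{ex:model}, $\sigma u/w$ is a quadratic polynomial in $x$. The next lemma replaces the fact that a polynomial is controlled by its values on an interval.

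\begin{lem}\label{lem:nondeg}
There is $R$ such that $|ju(x)|\leq C\sup_{B(x,R)}|\sigma u|$ for all leaves $L$ and all $x\in L$, $\xi\in\partial L$ and $u\in W(L)$.
\end{lem}

\begin{proof}
Otherwise we obtain in the limit a nonzero $u\in W(L)$ with $\sigma u=0$. Let $\gamma$ be a path in $L$ with neither endpoint equal to $\xi$. By hyperbolicity the $\xi$-lines starting on $\gamma$ all meet one compact set in forward time, and this set meets $L$ in a compact set. Since $u$ is unstable along these lines, it is bounded along $\gamma$. A bounded solution of (\ref{eqn:Jacobi}) is zero. Such a path $\gamma$ passes through every point of $L$, because $\dim L\geq2$ and only two directions are excluded. So $u=0$, a contradiction.
\end{proof}

\begin{definition}
A \emph{horofunction} for $(L,\xi)$ is a positive $w\in W(L)$ with $\sigma w=w$. Once $w$ is fixed, we write $\|e\|_x=|je(x)|/w(x)$ for any function $e$ defined near $x$.
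\end{definition}

Horofunctions exist after passing to a limit.

\begin{lem}\label{lem:horo}
If $W(L)\neq0$, then some limit of translates of $L$ has a horofunction.
\end{lem}

\begin{proof}
Fix $\xi\in\partial L$. By Lemma \ref{lem:nondeg} there are $u\in W(L)$ and $y\in L$ with $\sigma u(y)>0$. Put $x_k=\psi_{-k}y$ and fix a radius $r$. By (\ref{eqn:contract}), each point of $B(x_k,r)$ flows in time $k+O(r)$ to within $o(1)$ of $y$. So $\sigma u\to+\infty$ and $u-\sigma u\to0$ uniformly on these balls. Any limit of $u/|ju(x_k)|$, based at $x_k$, is therefore nonzero, nonnegative and equal to its stable part.
\end{proof}

Moving away from $\xi$, every element of $W(L)$ approaches a multiple of a horofunction.

\begin{lem}\label{lem:dom}
There is a bounded function $\theta(T)$, tending to $0$ as $T\to\infty$, with the following property. If $w$ is a horofunction for $(L,\xi)$, $u\in W(L)$, and $z=\psi_Tx$ with $T\geq0$, then
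\[ \|u-aw\|_x\leq\theta(T)\|u\|_z,\qquad\text{where } a=\frac{\sigma u(z)}{w(z)} . \]
In particular $\|u\|_x\leq C_1\|u\|_z$ for a uniform constant $C_1\geq1$.
\end{lem}

\begin{proof}
A point $y\in B(x,1)$ flows in time $T+O(1)$ to a point $y'$ within $Ce^{-\lambda T}$ of $z$. The function $\sigma u/w$ is constant on $\xi$-lines. So Proposition \ref{prop:leaf}(2), with (\ref{eqn:Gronwall}) and (\ref{eqn:Harnack}), gives
\[ \left|\frac uw(y)-\frac{\sigma u}{w}(y')\right|\leq Ce^{-2\lambda T}\|u\|_z . \]
Near $z$, the function $u/w(z)$ is bounded in $C^2$ by $C\|u\|_z$, and $\log w$ and $v^+_\xi$ are uniformly Lipschitz. Since $r^s$ and $r^u$ are uniformly continuous, $(\sigma u/w)(y')=a+o(1)\|u\|_z$ uniformly as $T\to\infty$. Now apply (\ref{eqn:sup}) to $u-aw$.
\end{proof}

We turn to the nonlinear equation. By a \emph{graph near $x\in L$} we mean the germ of a function $h$, with small jet, whose graph is part of a leaf in $Y$. It can be continued uniquely along any curve for as long as its jet stays small. Leaves are simply connected and form a compact family, so for each $R$ there is $\eps(R)$ such that $h$ extends to $B(x,R)$ when $|jh(x)|\leq\eps(R)$. If two graphs $h,h'$ have jets at $x$ of size at most $\eps\leq\eps(R)$, then subtracting their equations (\ref{eqn:graph}) gives
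\begin{equation}\label{eqn:defect}
\sup_{B(x,R)}|J(h-h')|\leq C_R\,\eps\,|j(h-h')(x)| .
\end{equation}

Let $Y'\subset Y$ be the set of limits of sequences taken from pairwise distinct traces of periodic leaves. It is nonempty, compact and saturated. We fix a minimal nonempty compact saturated subset $Y_0\subset Y'$, and from now on constants may depend on $Y_0$. By semicontinuity and minimality, $\dim W$ is constant on $Y_0$. So the spaces $\{ju(x):u\in W(L)\}$ form a continuous vector bundle over $Y_0$. For $L$ in $Y_0$ and a function $e$ near $x$, let $\pi_xe\in W(L)$ be the element whose jet at $x$ is the orthogonal projection of $je(x)$ to this bundle.

\begin{lem}\label{lem:approx}
Let $R$ be sufficiently large. If $L$ lies in $Y_0$ and $h,h'$ are graphs with jets at $x$ of size at most $\eps\leq\eps(R)$, then $e=h-h'$ satisfies
\[ \sup_{B(x,R)}|j(e-\pi_xe)|\leq C_R\,\eps\,|je(x)| . \]
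\end{lem}

\begin{proof}
We claim that for some $R$ and $C$, every $C^2$ function $e$ on $B(x,R)$ satisfies
\[ |j(e-\pi_xe)(x)|\leq C\sup_{B(x,R)}|Je| . \]
If not, there are functions $e_k$ on balls $B(x_k,k)$ with $\pi_{x_k}e_k=0$, $|je_k(x_k)|=1$ and $\sup|Je_k|\to0$. A limit is a nonzero $u\in W(L)$, and $\pi_xu=0$ by the continuity of the bundle. This is absurd. The lemma follows from the claim, (\ref{eqn:Gronwall}) and (\ref{eqn:defect}).
\end{proof}

We fix $R\geq2$ for which Lemmas \ref{lem:nondeg} and \ref{lem:approx} both hold. The errors in Lemma \ref{lem:approx} can be summed along a $\xi$-line of any length.

\begin{prop}\label{prop:continue}
There are $\eps_0,K>0$ with the following property. Let $L$ lie in $Y_0$, let $w$ be a horofunction for $(L,\xi)$, and let $z=\psi_Tx$ with $T\geq0$. Suppose that $h,h'$ are graphs near $z$ with
\[ \|h\|_z\leq A,\qquad \|h'\|_z\leq A,\qquad Aw(x)\leq\eps_0 . \]
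Then both can be continued along the $\xi$-line back to $x$, and $e=h-h'$ satisfies
\[ \|e-\pi_ze\|_x\leq KA\,w(x)\,\|e\|_z . \]
\end{prop}

\begin{proof}
Choose points $z=z_0,z_1,\dots,z_N=x$ on the line at unit time steps, except that the last step may be shorter. As $w$ is stable, $\sum_kw(z_k)\leq Cw(x)$. We show by induction on $m$ that
\[ \|h\|_{z_m}\leq2C_1A,\qquad\|h'\|_{z_m}\leq2C_1A,\qquad\|e\|_{z_m}\leq2C_1\|e\|_z . \]
Assume this at $z_k$ for all $k<m$, and put $u_k=\pi_{z_k}e$. If $\eps_0$ is small, both graphs extend to $B(z_k,R)$, and Lemma \ref{lem:approx} gives
\[ \|e-u_k\|_{z_{k+1}}\leq CA\,w(z_k)\|e\|_z . \]
The same bound holds at $z_{k+1}$ for $u_{k+1}-u_k=\pi_{z_{k+1}}(e-u_k)$. These differences lie in $W(L)$, so Lemma \ref{lem:dom} carries their bounds to $z_m$. Summing,
\[ \|e-u_0\|_{z_m}\leq CA\sum_{k<m}w(z_k)\,\|e\|_z\leq KA\,w(x)\|e\|_z . \]
Also $\|u_0\|_{z_m}\leq C_1\|e\|_z$. If $K\eps_0\leq1$, this proves the bound for $e$ at $z_m$. The same argument for the pairs $(h,0)$ and $(h',0)$ proves the other two bounds. The last display with $m=N$ is the assertion.
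\end{proof}

\section{The pencil structure}

In this section we prove Theorem \ref{thm:pencil}. Proposition \ref{prop:interval} produces a continuous family of leaves, Proposition \ref{prop:exists} enlarges it to a pencil, and Proposition \ref{prop:periodic} moves this pencil onto every periodic leaf.

Let $L$ lie in $Y_0$ and let $w$ be a horofunction for $(L,\xi)$. We say that $a\in[-1,1]$ is \emph{attained} if there is a graph $h$, continued along a forward half of a $\xi$-line, such that
\[ \|h-aw\|_{\psi_tx}\to0\quad\text{as } t\to\infty. \]
By (\ref{eqn:Gronwall}) and (\ref{eqn:defect}) the convergence is then uniform on the balls $B(\psi_tx,1)$. So by (\ref{eqn:contract}) the choice of line does not matter.

Suppose that $a$ and $a'$ are attained by $h$ and $h'$. We apply Proposition \ref{prop:continue}, let $T\to\infty$, and use Lemma \ref{lem:dom}. This gives
\begin{equation}\label{eqn:attained}
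\|h-h'-(a-a')w\|_x\leq C|a-a'|\,w(x)\quad\text{whenever } w(x)\leq\eps_1,
\end{equation}
with uniform $C$ and $\eps_1$. The case $h'=0$, $a'=0$ shows that the rate of convergence in the definition is uniform. Hence, for fixed $a$, the property of being attained passes to limits of $(x,L,\xi,w)$ with $w(x)=1$.

\begin{prop}\label{prop:interval}
There is a horofunction on a leaf in $Y_0$ for which a whole open interval of numbers is attained.
\end{prop}

\begin{proof}
Let $Z$ be the space of quadruples $(x,L,\xi,w)$ modulo $\Gamma$, where $L$ lies in $Y_0$, $w$ is a horofunction for $(L,\xi)$, and $w(x)=1$. It is nonempty by Lemma \ref{lem:horo}. Indeed, a leaf $L$ in $Y'$ is a limit of nonzero graphs, and after normalizing their jets these subconverge to a nonzero element of $W(L)$ by (\ref{eqn:defect}). It is compact by (\ref{eqn:Harnack}).

Consider the nonempty closed subsets of $Z$ which are invariant under moving $x$ within $\{w=1\}$. By Zorn's lemma there is a minimal one, $Z_0$. The set where a given number is attained is closed and invariant. So a number attained at one point of $Z_0$ is attained at all of them.

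Fix $(x,L,\xi,w)\in Z_0$ and write $x_t=\psi_tx$. Since $Y_0\subset Y'$, there are graphs $h_i$ near $x$, with $jh_i(x)\to0$, which belong to periodic leaves with distinct traces. We may assume that none of these traces equals $Y_0$. Fix a small $A>0$ and continue $h_i$ along $x_t$ for as long as $\|h_i\|_{x_t}\leq A$. If this went on forever, we would have $jh_i(x_t)\to0$. The compact trace of $h_i$ would then meet $Y_0$, and by minimality would equal it. So there is a first time $T_i$ with $\|h_i\|_{x_{T_i}}=A$, and $T_i\to\infty$.

Extend the germ of $h_i$ at $x_t$ to $B(x_t,R)$. Then $(\sigma h_i/w)(y)$ is a continuous function on the connected set
\[ \{(t,y):0\leq t\leq T_i,\ y\in B(x_t,R)\}, \]
and $\|h_i\|_y\leq CA$ on this set. Its value at $(0,x)$ tends to zero. For $t=T_i$, Lemma \ref{lem:approx} shows that $\|h_i-\pi_{x_t}h_i\|_y\to0$ uniformly on $B(x_t,R)$, since $w(x_{T_i})\to0$. By Lemma \ref{lem:nondeg} and (\ref{eqn:Harnack}), the function therefore takes a value of modulus at least $cA$, with $c>0$ independent of $i$. After passing to a subsequence, these values have the same sign. Let $I$ be $(0,cA)$ or $(-cA,0)$ accordingly.

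Fix $a\in I$. For large $i$ there is a pair $(t_i,y_i)$ at which $\sigma h_i/w=a$. As $a\neq0$, we have $t_i\to\infty$, and so $w(y_i)\to0$. Follow the $\xi$-line backward from $y_i$ to a point $x'_i=\psi_{-\tau_i}y_i$ with $w(x'_i)=1$. Then $\tau_i\to\infty$, and $(x'_i,L,\xi,w)\in Z_0$. By Lemma \ref{lem:approx}, $u_i=\pi_{y_i}h_i$ satisfies $(\sigma u_i/w)(y_i)\to a$. Since $A$ is small, Proposition \ref{prop:continue} continues $h_i$ from $y_i$ back to $x'_i$. Together with Lemma \ref{lem:dom} it gives, for each fixed $t\geq0$,
\[ \|h_i-aw\|_{\psi_tx'_i}\leq CA^2w(\psi_tx'_i)+CA\,\theta(\tau_i-t)+o(1). \]
As $i\to\infty$ the last two terms vanish, and the first is at most $Ce^{-\lambda t}$. So $a$ is attained at any limit of $(x'_i,L,\xi,w)$. Such a limit lies in $Z_0$, so $a$ is attained at every point of $Z_0$.
\end{proof}

\begin{prop}\label{prop:exists}
There is a pencil.
\end{prop}

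\begin{proof}
Let the numbers $a\in I$ be attained by graphs $h_a$ over $(L,\xi,w)$. Choose $x$ far along a $\xi$-line. By (\ref{eqn:attained}), (\ref{eqn:defect}) and (\ref{eqn:Gronwall}),
\[ |j(h_a-h_{a'}-(a-a')w)|\leq\tfrac12|a-a'|\,w\quad\text{on } B(x,1) \]
for all $a,a'\in I$. So $h_a$ is strictly increasing in $a$ and depends continuously on $a$ in $C^1$, and these graphs foliate an open subset of $\Mt$. The leaves containing them have $\xi$ in their limit sets. They are therefore unions of $\xi$-lines, by Proposition \ref{prop:leaf}.

Inside this open set choose a small open piece $\Sigma$ of a level set of $b$. Each $\xi$-line meets $\Sigma$ at most once, so the leaves define a pencil on $U=\bigcup_t\psi_t(\Sigma)$. For $z\in\Sigma$, (\ref{eqn:contract}) shows that $U$ contains balls about $\psi_{-k}z$ whose radii tend to infinity. Translate their centers into a compact set and apply Lemma \ref{lem:Lip}.
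\end{proof}

Next we slide the leaves of this pencil until one of them touches a given periodic leaf at infinity.

\begin{prop}\label{prop:periodic}
Theorem \ref{thm:pencil} holds for periodic leaves.
\end{prop}

\begin{proof}
Let $\nu$ be a pencil with center $\xi$, and put
\[ D(x)=\{\eta\in\partial\Mt:g(v^+_\eta(x),\nu(x))>0\}. \]
By Proposition \ref{prop:leaf}, the sign of $g(v^+_\eta,\nu)$ is constant along each leaf of the pencil. Let $P$ be a periodic leaf and fix $x_0\in\Mt$. After translating $P$, we may assume that $\partial P\subset D(x_0)$. Then the set
\[ O=\{x\in\Mt:\partial P\subset D(x)\} \]
is open and nonempty. It is not all of $\Mt$. Indeed, any $\eta\in\partial P$ differs from $\xi$, so there is a path from $\eta$ to $\xi$. This path lies in a leaf of the pencil, and $\eta\notin D(x)$ for $x$ on it.

Let $L$ be the leaf of the pencil through a boundary point of $O$. Along $L$ we have $g(v^+_\eta,\nu)\geq0$ for all $\eta\in\partial P$, with equality for some $\eta_0$. The inequality shows that $L$ and $P$ have no transverse intersection. The equality shows that both contain $\eta_0$-lines, so there are points $y_k\in L$ and $y'_k\in P$ with $d(y_k,y'_k)\to0$. The tangent planes at these points must also approach each other, as otherwise the leaves would cross.

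Translate $y'_k$ into a compact set by the stabilizer $\Gamma_P$ of $P$. By Lemma \ref{lem:Lip}, the translates of $\nu$ or of $-\nu$ subconverge to a pencil which has $P$ as a leaf. The centers of all such pencils form a nonempty closed $\Gamma_P$-invariant subset of $\partial P$. As $\Gamma_P$ acts cocompactly on $P$, its limit set is the sphere $\partial P$, on which it acts minimally. So every point of $\partial P$ is a center.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Let $x\in L$. Choose pointed periodic leaves $(x_k,P_k)$ converging to $(x,L)$, and unit vectors tangent to $P_k$ at $x_k$ converging to $v^+_\xi(x)$. Their forward endpoints $\xi_k\in\partial P_k$ converge to $\xi$. By Proposition \ref{prop:periodic} there are pencils with center $\xi_k$ containing $P_k$. By Lemma \ref{lem:Lip} they subconverge to the required pencil.
\end{proof}

\section{Finsler metrics}

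Theorem \ref{thm:main} determines the geodesics of a Finsler metric. A standard argument with invariant forms then recovers the metric itself.

\begin{proof}[Proof of Corollary \ref{cor:Finsler}]
Parametrize the geodesics by the arc length of any Riemannian metric. The resulting semi-spray flow is Anosov, satisfies (\ref{eqn:transverse}) by \cite{PP}, and preserves a positive multiple of the Liouville density. By Theorem \ref{thm:main}, $\mathcal F$ has the same unparametrized geodesics as an arithmetic hyperbolic metric $g_0$.

Let $\omega$ and $\omega_0$ be the Hilbert forms of $\mathcal F$ and $g_0$, viewed on the unit tangent bundle of $g_0$. The generator of the geodesic flow of $g_0$ lies in the kernel of $d\omega$, so $d\omega$ is invariant under this flow. It therefore vanishes on pairs of stable vectors and on pairs of unstable vectors. In an orthonormal frame, the pairing that it induces between stable and unstable vectors is an $(n-1)\times(n-1)$ matrix. This matrix is invariant under the frame flow, which is ergodic on each component of the frame bundle \cite{Moore}. So it is locally constant, and hence commutes with $\mathrm{SO}(n-1)$. It is symmetric because $d\omega$ vanishes on the fibers. Thus it is scalar, and $d\omega=c\,d\omega_0$ for a constant $c$.

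The closed form $\omega-c\,\omega_0$ vanishes on vertical vectors, so it is the pullback of a closed one-form $\beta$ on $M$. Evaluating on a lift of $v$ gives $\mathcal F(v)=c|v|_{g_0}+\beta(v)$. Finally $c>0$ since $\mathcal F(v)+\mathcal F(-v)>0$, and we absorb $c$ into $g_0$.
\end{proof}

\appendix

\section{The sphere at infinity}

The facts in this appendix are familiar for geodesic flows. We check that they need only the Anosov property and (\ref{eqn:transverse}).

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
By (\ref{eqn:transverse}), both $E^s$ and $E^u$ have rank $n-1$. A weak stable manifold in $S\Mt$ is complete and uniformly transverse to the fibers. So it covers $\Mt$, and it is the graph of a unit vector field $v$ with uniformly bounded derivative. Let $\psi_t$ be the flow of $v$. The one-form which equals $1$ on $X$ and vanishes on $E^s$ is closed on the weak stable manifold. Its primitive gives a function $b$ on $\Mt$ with
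\[ |db|\leq C,\qquad b\circ\psi_t=b+t,\qquad\left\|d\psi_t|_{\ker db}\right\|\leq Ce^{-\lambda t}\quad(t\geq0). \]
The first two properties show that paths are uniform quasi-geodesics. To get (\ref{eqn:contract}), push a segment from $x$ to $y$ along the flow into the level set of $b$ through $x$, and use the third property.

Push a loop of length $\ell$ along the flow into the level set $\{b=T\}$, with $T$ large. It sweeps out area at most $C\ell$, and its length tends to zero as $T\to\infty$. So $\Mt$ satisfies a linear isoperimetric inequality, and is hyperbolic \cite{Gromov}. By the Morse lemma the endpoint maps $S\Mt\to\partial\Mt$ are continuous. The forward one is constant on weak stable manifolds, and by symmetry the backward one is constant on weak unstable manifolds.

Let $\Lambda$ be the space of weak unstable manifolds. It is homeomorphic to each fiber $S_x\Mt$. Let $\epsilon:\Lambda\to\partial\Mt$ be the backward endpoint map. With $v$ as above, let $\xi$ be the forward endpoint of its orbits. The level set $H=\{b=0\}$ is the projection of a strong stable manifold, so $H\cong\Real^{n-1}$. The map $\kappa:H\to\Lambda$ which sends $y$ to the weak unstable manifold of $v(y)$ is a local homeomorphism, by transversality.

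We claim that $\epsilon\circ\kappa$ is a homeomorphism onto $\partial\Mt\setminus\{\xi\}$. Two orbits of $\psi_t$ with the same backward endpoint stay at bounded distance, so they coincide by (\ref{eqn:contract}). If $x_k\to\eta\neq\xi$, the forward orbits of the $x_k$ meet a fixed compact set, and they subconverge to an orbit coming from $\eta$. If $y_k$ leaves every compact subset of $H$, then the orbits through the $y_k$ leave every compact subset of $\Mt$, so their backward endpoints tend to $\xi$. Thus $\epsilon\circ\kappa$ is a continuous proper bijection, which proves the claim.

It follows that $\partial\Mt\cong\mathbb{S}^{n-1}$. Letting $v$ vary, we also see that $\epsilon$ is a local homeomorphism, and so a covering. As $n\geq3$, it is a homeomorphism. The forward endpoint map is treated in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:leaf}]
We first work modulo $\Real X$. The spaces $T=T_v(SL)$ form a continuous invariant bundle of rank $2(n-2)$ over the compact space of pairs $(v,\nu)$. Since $T\cap V$ has dimension $n-2$, condition (\ref{eqn:transverse}) shows that $T\cap E^s$ and $T\cap E^u$ have dimension at most $n-2$. The flow carries a complement of $T\cap E^s$ in $T$ towards $E^u$. Passing to an accumulation point of the orbit, we find that this complement also has dimension at most $n-2$. Hence $\dim(T\cap E^s)=n-2$, and likewise for $E^u$. Any two of $T\cap E^s$, $T\cap E^u$ and $T\cap V$ are therefore complementary in $T$.

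Consequently $E^s$, $E^u$ and $V$ project to three distinct lines in the plane $T(SM)/T(SL)$. In the coordinates $(u,\dot u)$ the last line is $u=0$. Let $r^s$ and $r^u$ be the slopes of the first two. They are continuous and distinct, and the decay estimates come from the Anosov property. The ratio of a positive unstable solution to a positive stable one tends to infinity, so $r^u>r^s$. This proves (2).

The splitting of $T$ shows that the flow on $SL$ is uniformly hyperbolic. Its derivatives are uniformly bounded, so the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH} gives it local weak stable manifolds. These have dimension $n-1$, are transverse to the fibers of $SL$, and lie in weak stable manifolds of $S\Mt$. So the closed set of points of $L$ at which $v^+_\xi$ is tangent to $L$ is also open, and it is either empty or all of $L$. The same holds for $v^-_\xi$. When $v^+_\xi$ is tangent, the proof of (\ref{eqn:contract}) applies inside $L$.

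Fix such a $\xi$. Choose $\delta>0$ so that $d_L\leq\delta$ implies $d_{\Mt}\geq d_L/2$. Let $x,y\in L$ have $d_{\Mt}(x,y)\leq R$. After moving $y$ along its $\xi$-line for a bounded time, we may assume that $b(x)=b(y)$. Then $d_{\Mt}(\psi_tx,\psi_ty)<\delta/2$ for all $t\geq t_0(R)$, while $d_L(\psi_tx,\psi_ty)\to0$. By continuity $d_L(\psi_{t_0}x,\psi_{t_0}y)<\delta$. So $d_L(x,y)\leq C_R$, and $x=y$ if they have the same image in $\Mt$. Thus $L$ is properly embedded.

If $v^+_\xi$ is tangent to $L$, then clearly $\xi\in\partial L$. Conversely, let $x_k\in L$ tend to $\xi$, and choose $\eta\neq\xi$ with $v^-_\eta$ tangent to $L$. The paths from $\eta$ through $x_k$ lie in $L$ and meet a fixed compact set. They subconverge to a path in $L$ ending at $\xi$, so $v^+_\xi$ is tangent to $L$. The argument for $v^-_\xi$ is the same.
\end{proof}

\section{The axiom of hyperplanes}

The local part of the next proposition is classical and goes back to Douglas \cite{Douglas} and Weyl \cite{Weyl}. The global part is a variant of the developing map argument for hyperbolic projective structures, compare \cite{Kobayashi}.

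\begin{prop}\label{prop:flat}
If every hyperplane of $\Mt$ is tangent to a leaf, then $M=\Omega/\Gamma$ for a properly convex domain $\Omega$, and the paths are the lines of $\Omega$.
\end{prop}

\begin{proof}
Extend $F$ to $T_xM\setminus0$ so that it is positively homogeneous of degree two, and put
\[ G(v)=F(v)-\frac{\mathrm{div}F(v)}{n+1}\,v, \]
with the divergence taken in $T_xM$. Then $\mathrm{div}\,G=0$. By (\ref{eqn:II}), $g(G,\nu)$ is a quadratic form on $\nu^\perp$ for each $\nu$. So the third derivative $B=D^3G_v$ has $B(a,a,a)\in\mathrm{span}\{a,v\}$, and $B(v,\cdot,\cdot)=0$ by homogeneity. Hence $B(a,a,a)\equiv\mu(a)a$ modulo $v$ for a quadratic form $\mu$. The trace of $B(a,a,\cdot)$ is then $\frac{n+1}{3}\mu(a)$, and it vanishes because $\mathrm{div}\,G=0$. Thus $B=\tau\otimes v$ for a symmetric trilinear form $\tau$. The symmetry of $D^4G$ gives $\tau(a,a,c)d\equiv\tau(a,a,d)c$ modulo $v$, so $\tau=0$ as $n\geq3$. Therefore $G$ is quadratic, and the paths are the unparametrized geodesics of the torsion free connection $\nabla-G$.

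Since each hyperplane is tangent to a totally geodesic hypersurface, the curvature of this connection has $R(a,c)c\in\mathrm{span}\{a,c\}$. The same then holds for its projective Weyl tensor $\mathcal W$. As $\mathcal W$ is trace free, taking traces first in $a$ and then in $c$ gives $\mathcal W(a,c)c=0$, and the Bianchi identity gives $\mathcal W=0$. By Weyl's theorem the connection is projectively flat. So there is an equivariant local diffeomorphism $\mathrm{dev}:\Mt\to\mathbb{S}^n$ which sends paths into great circles.

Fix $x$, and let $\ell(v)$ be the spherical length of the developed forward ray of $v\in S_x\Mt$. Along this ray, the solutions of (\ref{eqn:Jacobi}) are a fixed positive function times the restrictions of linear functions on $\Real^{n+1}$. So the initial slope $\dot u/u$ of a solution corresponds, by an increasing homeomorphism $\Real\to(0,\pi)$ which depends continuously on $(v,\nu)$, to the angle at which the linear function first vanishes. A solution has a zero in positive time exactly when its initial slope is less than $r^s$. Hence $\ell(v)$ is the angle corresponding to $r^s$. In particular $\ell$ is continuous and less than $\pi$.

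The developed rays thus fill a star-shaped open set $\Omega$, and following the rays defines a local diffeomorphism $\Omega\to\Mt$ which is a right inverse of $\mathrm{dev}$. It is proper, because $\ell$ is continuous and paths are uniform quasi-geodesics. So it is onto, and $\mathrm{dev}$ is a diffeomorphism onto $\Omega$. As $x$ was arbitrary, $\Omega$ is convex. Along each complete path, (\ref{eqn:Jacobi}) has two independent solutions without zeros, so $\Omega$ contains no open half of a great circle. Therefore $\Omega$ is properly convex.
\end{proof}

\end{document}
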